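\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{main}{Theorem}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ord}{\operatorname{ord}}

\title{On the number of soluble binomial Thue equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $k\geq 3$, let $N_k(H)$ be the number of pairs of positive integers $a,b\leq H$ for which
\[ ax^k-by^k=1 \]
is soluble in positive integers. Dietmann and Marmon bounded $N_k(H)$ under the $abc$ conjecture, and deduced that almost all locally soluble binomial Thue equations violate the Hasse principle. We prove this unconditionally for every $k\geq3$, and for $k\geq 5$ we obtain the asymptotic formula $N_k(H)\sim(2\zeta(k-1)/\zeta(k)-1)H$. We also count the integral points on the twists $Dy^k=f(x)$ of a superelliptic curve when $k\geq 7\deg f$. A bound from linear forms in logarithms sorts the large solutions into few clusters, and an interpolation determinant shows that each cluster is small.
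\end{abstract}

\section{Introduction}

For $k\geq3$, we write $N_k(H)$ for the number of pairs of positive integers $a,b\leq H$ such that the binomial Thue equation
\begin{equation}\label{thue} ax^k-by^k=1 \end{equation}
has a solution in positive integers $x$ and $y$. A random Thue equation is expected to be insoluble, even if it is soluble everywhere locally; see \cite{AB,Faye} for results on general binary forms. The difficulty lies in the large solutions. The known bounds for $x$ and $y$ are exponential in a power of $H$, which is far beyond the range in which solutions can be counted directly.

Dietmann and Marmon \cite{DM} studied this question for binomial forms, using the $abc$ conjecture to exclude large solutions. Under that conjecture they showed that $N_3(H)\ll H^{47/27+\varepsilon}$, and that $N_k(H)\ll H^{1+\varepsilon}$ for $k\geq4$. As far as we know, no unconditional power saving over the trivial bound $H^2$ has been obtained for any $k$. We prove the following.

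\begin{main}\label{T1}
Let $k\geq3$ and $\varepsilon>0$. Then
\[ N_k(H)=\left(\frac{2\zeta(k-1)}{\zeta(k)}-1\right)H+O\bigl(H^{19/(4k)+\varepsilon}\bigr). \]
\end{main}

For $k\geq5$ this is an asymptotic formula. For $k=3$ and $k=4$ it is only an upper bound. The exponent $19/12$ for $k=3$ is smaller than the conditional exponent $47/27$, whereas the exponent $19/16$ for $k=4$ is larger than the conditional exponent $1$. In every case the bound removes the $abc$ conjecture from \cite[Theorem~1]{DM}.

\begin{maincor}\label{C2}
Let $k\geq3$ and $\varepsilon>0$. Among the equations $ax^k+by^k=1$ with $0<|a|,|b|\leq H$ that are soluble over $\mathbb R$ and over every $\mathbb Z_p$, the proportion soluble over $\mathbb Z$ is $O(H^{-1+\varepsilon}+H^{19/(4k)-2+\varepsilon})$. In particular, almost all of them violate the Hasse principle.
\end{maincor}

Our method works over any number field, and so it also applies to power values of polynomials. Let $f\in\mathbb Z[x]$ have degree $n\geq2$, leading coefficient $a_0$, and no multiple roots, and consider the twists
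\begin{equation}\label{twist} Dy^k=f(x). \end{equation}
For $k=2$ and genus at least two, Granville \cite{Gr} conjectured that the number of squarefree $|D|\leq B$ giving a non-trivial integral point grows like a constant times $B^{1/n}$. We do not treat $k=2$, but we establish this rate of growth for all large $k$. Write $\varrho(m)$ for the number of roots of $f$ modulo $m$.

\begin{main}\label{T3}
Let $k\geq7n$. The number of integer solutions $(D,x,y)$ of (\ref{twist}) with $0<|D|\leq B$ and $y\geq1$ is
\[ c_fB^{1/n}+O\bigl(B^{1/n-1/(16n^2)}\bigr),\qquad\text{where}\quad c_f=\frac{2}{|a_0|^{1/n}}\sum_{y\geq1}\frac{\varrho(y^k)}{y^{k-k/n}}>0. \]
\end{main}

Our starting point is the determinant method of Bombieri and Pila \cite{BP}, in the approximate form due to Heath-Brown \cite{HB}. It was applied to equation (\ref{thue}) by Dietmann and Marmon \cite{DMtwins} and by Reuss \cite{Reuss}, and the constant $9/2$ in (\ref{adm}) below already occurs in that work. Those arguments require $x$ and $y$ to be bounded by a power of $H$. To remove this restriction, we let the degree in $b/a$ grow with the height of the solution, and we fill the extra rows of the determinant with derivatives along the curves $by^k/(ax^k)=\text{constant}$. The number of solutions needed to form the determinant is then independent of their height. Determinants with rows of derivatives are familiar from the work of Laurent \cite{Laurent}. Our zero estimate is a Wronskian argument in the tradition of Thue and Siegel, and the idea of exploiting $k$th roots of rationals close to $1$ belongs to the same tradition; see \cite{BM}.

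The paper is organised as follows. In Section 2 we count the small solutions of (\ref{thue}) and (\ref{twist}), which supply the main terms. In Section 3 we use a bound from linear forms in logarithms to divide the large solutions into clusters of binomial Thue equations. In Section 4 we show that a cluster has bounded size unless many of its points lie on the graph of a rational function. We deal with these graphs in Section 5, and complete the proofs there.

Throughout, $H$ is large, and implied constants may depend on $k$, $f$, $\varepsilon$ and the small parameter $\eta$ introduced in Section 3.

\section{The case of small solutions}

Put $\kappa=19/(4k)$. By a \emph{solution} of (\ref{thue}) we mean a quadruple $(a,b,x,y)$ of positive integers with $a,b\leq H$ that satisfies it. Necessarily $\gcd(a,b)=\gcd(x,y)=1$. We call the solution \emph{small} if $xy\leq H^\kappa$, and \emph{large} otherwise. The next lemma refines the count of small solutions in \cite{DM}.

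\begin{lemma}\label{small1}
For given coprime positive integers $x$ and $y$, there are $H/\max(x,y)^k+O(1)$ solutions of (\ref{thue}). The number of small solutions is
\[ \left(\frac{2\zeta(k-1)}{\zeta(k)}-1\right)H+O(H^\kappa\log H). \]
\end{lemma}

\begin{proof}
The integer $a$ must lie in one residue class modulo $y^k$ and satisfy $x^{-k}<a\leq\min(H,(Hy^k+1)/x^k)$, and it determines $b$. This proves the first statement. There are $O(H^\kappa\log H)$ pairs with $xy\leq H^\kappa$, and
\[ \sum_{\gcd(x,y)=1}\frac1{\max(x,y)^k}=1+2\sum_{m\geq2}\frac{\varphi(m)}{m^k}=\frac{2\zeta(k-1)}{\zeta(k)}-1. \]
The terms with $xy>H^\kappa$ have $\max(x,y)>H^{\kappa/2}$, so their sum is $O(H^{\kappa-k\kappa/2})$. Since $k\kappa/2>1$, they change the main term by $O(H^\kappa)$.
\end{proof}

When working with equation (\ref{twist}), we always assume that $k\geq7n$ and put $H=B^{1/n}$.

\begin{lemma}\label{small2}
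The number of solutions of (\ref{twist}) with $0<|D|\leq B$ and $1\leq y\leq H^{29/30}$ is $c_fH+O(H^{29/30+\varepsilon})$.
\end{lemma}

\begin{proof}
For each $y$ we count the $x$ with $y^k\mid f(x)$ and $0<|f(x)|\leq By^k$. Apart from $O(1)$ integers, the last condition is equivalent to $|x|\leq(By^k/|a_0|)^{1/n}$. The count is therefore
\[ 2|a_0|^{-1/n}H\varrho(y^k)y^{k/n-k}+O(\varrho(y^k)). \]
As $f$ has no multiple roots, $\varrho$ is bounded on prime powers, so $\varrho(y^k)\ll y^\varepsilon$. We now sum over $y$. Since $k-k/n\geq7$, the tail of the series contributes $O(1)$.
\end{proof}

\section{Clusters of binomial Thue equations}

We start with a bound for the solutions. It is the case $K=\mathbb Q$, $S=\{\infty\}$ of a theorem of B\'erczes, Evertse and Gy\H{o}ry, proved using linear forms in logarithms.

\begin{proposition}[{\cite[Theorem~2.1]{BEG}}]\label{baker}
Let $g\in\mathbb Z[x]$ have degree $m\geq2$ and no multiple roots, let $D\neq0$ be an integer, and let $k\geq3$. Suppose that $D$ and the coefficients of $g$ have absolute value at most $T$. Then all integer solutions of $Dy^k=g(x)$ satisfy
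\[ \log\max(1,|x|,|y|)\leq(6m)^{14k^3m^3}\,T^{8k^2m^3}. \]
\end{proposition}

Taking $g=ax^k-1$ or $g=f$, we see that $\log\max(|x|,|y|)\leq H^{O(1)}$ in both of our problems. The only use we make of this is that $O(\log H)$ ranges of the form $[T,T^{1+\eta}]$ cover all large solutions.

Let $F\subset\mathbb C$ be a number field. A \emph{point} is a quadruple $z=(a,b,u,v)$ of non-zero integers of $F$. To it we attach
\[ r=b/a,\qquad s=v/u,\qquad\theta=rs^k. \]
Let $G>1$ and $\lambda,\chi,\tau>0$. A finite set $\cZ$ of points is a \emph{cluster} with parameters $(G,\lambda,\chi,\tau)$ if the following conditions hold.
\begin{enumerate}
\item[(I)] For each embedding $\sigma:F\to\mathbb C$ there is $\mu\in\mathbb C^*$ such that every $z\in\cZ$ satisfies
\begin{gather*}
|\sigma(ab)|\leq G^2,\qquad|\sigma(uv)|\leq G^{2\chi},\\
\sigma(r)=\mu^k(1+w),\qquad\sigma(s)=\mu^{-1}(1+w)^{-1/k}(1+w')^{1/k},
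\end{gather*}
for some $w=w_z$ and $w'=w'_z$ with $|w|\leq G^{-\lambda}$ and $|w'|\leq G^{-\tau}$. We use principal branches, and we note that $\sigma(\theta)=1+w'$.
\item[(II)] Different points of $\cZ$ have different values of $r$, and different values of $\theta$.
\end{enumerate}
For $0<\eta<1$ and $d\in\{1,2\}$, we call the cluster \emph{$(\eta,d)$-admissible} if $\eta\leq\lambda\leq2$ and
\begin{equation}\label{adm} \lambda\tau\geq\frac92(1+\eta)\left(\chi+\frac\lambda{2d}\right). \end{equation}
No upper bound is imposed on $\chi$.

\subsection*{Case 1: the equation $ax^k-by^k=1$}

Here $F=\mathbb Q$, and we regard a solution $(a,b,x,y)$ as a point.

\begin{lemma}\label{clust1}
Let $0<\eta\leq1/(32k)$ and $\lambda=(1+8\eta)\kappa$. Any set of large solutions with $ab>H^\kappa$ and with distinct pairs $(a,b)$ is a union of $O(H^\lambda(\log H)^3)$ clusters, each of which is $(\eta,2)$-admissible and has $H^{\kappa/2}\leq G\leq H$.
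\end{lemma}

\begin{proof}
We classify the solutions in three steps. First, we choose $G=H/2^i$ with $G/2<\sqrt{ab}\leq G$. Then $H^{\kappa/2}\leq G\leq H$, and there are $O(\log H)$ choices. Second, since $\sqrt{xy}>G^{\kappa/2}$, we may choose $\chi=(1+\eta)^j\kappa/2$ with $j\geq1$ and
\[ G^{\chi/(1+\eta)}<\sqrt{xy}\leq G^\chi. \]
By Proposition \ref{baker} there are $O(\log H)$ choices for $\chi$. Third, we divide the range $[-\log H,\log H]$ of $\log r$ into $O(H^\lambda\log H)$ intervals of length $G^{-\lambda}/2$.

Consider one class, and take $\mu>0$ such that $\log\mu^k$ is the left endpoint of its interval. Then $0\leq w\leq G^{-\lambda}$. We have $\theta=1-1/(ax^k)$, and
\[ ax^k>\sqrt{ab}\,(xy)^{k/2}>\tfrac12G^{1+k\chi/(1+\eta)}\geq G^\tau,\qquad\text{where }\tau=\frac{1+k\chi}{1+\eta}. \]
So (I) holds.

The values of $r$ are distinct because $\gcd(a,b)=1$. Suppose that two solutions in the class, with $r=b/a>r^*=b^*/a^*$, have the same $\theta$. Then $r/r^*=(m_1/m_2)^k$ for coprime positive integers $m_1>m_2$. As $m_1^k\mid a^*b$ and $m_2^k\mid ab^*$, we have $m_2^{2k}\leq(m_1m_2)^k\leq G^4$. Hence $r/r^*\geq1+1/m_2\geq1+G^{-2/k}$. But $r/r^*\leq1+G^{-\lambda}$ and $\lambda>2/k$, a contradiction. So (II) holds.

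It remains to check admissibility. We have $\eta\leq\lambda\leq\frac54\cdot\frac{19}{12}<2$. The value of $\kappa$ is chosen so that
\[ \kappa(1+k\chi)-\frac92\left(\chi+\frac\kappa4\right)=\frac14\left(\chi-\frac\kappa2\right)\geq0. \]
Multiplying by $1+8\eta$, and using $\lambda\leq2\kappa\leq4\chi$, we obtain
\[ \lambda(1+k\chi)\geq\frac92\left(\chi+\frac\lambda4+8\eta\chi\right)\geq\frac92(1+4\eta)\left(\chi+\frac\lambda4\right). \]
Since $1+4\eta\geq(1+\eta)^2$, this gives (\ref{adm}) with $d=2$.
\end{proof}

\subsection*{Case 2: the equation $Dy^k=f(x)$}

Here $F$ is the splitting field of $f$, and $\alpha_1,\dots,\alpha_n$ are its roots. We first carry out the classical factorisation, keeping track of the size of the coefficients.

\begin{lemma}\label{factor}
There is a positive integer $c$, depending only on $f$ and $k$, with the following property. For each solution of (\ref{twist}) with $Dy\neq0$ there are non-zero algebraic integers $A_i,\xi_i\in\mathbb Q(\alpha_i)$ such that
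\[ c(x-\alpha_i)=A_i\xi_i^k\quad(1\leq i\leq n),\qquad|A_i|\gg1,\qquad|A_1\cdots A_n|\ll|D|. \]
Moreover, if an automorphism of $F$ sends $\alpha_i$ to $\alpha_j$, then it sends $(A_i,\xi_i)$ to $(A_j,\xi_j)$, and $|A_i|\asymp|A_j|$.
\end{lemma}

\begin{proof}
Choose one root $\alpha$ of each irreducible factor of $f$. In $\mathbb Q(\alpha)$, write the ideal generated by $a_0(x-\alpha)$ as $\mathfrak d\mathfrak x^k$, with $\mathfrak d$ free of $k$th powers. Let $p$ be a prime dividing $f(x)$ but not $a_0\operatorname{disc}(f)$. Since $x$ is a simple root of $f$ modulo $p$, exactly one prime ideal $\mathfrak p$ above $p$, in exactly one of these fields, divides $x-\alpha$. It has norm $p$, and
\[ \ord_{\mathfrak p}(x-\alpha)=\ord_pf(x)\equiv\ord_pD\pmod k. \]
Thus $\ord_{\mathfrak p}\mathfrak d\leq\ord_pD$. The primes dividing $a_0\operatorname{disc}(f)$ contribute $O(1)$ to each norm, so $\prod_\alpha N\mathfrak d\ll|D|$.

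Choose $\xi$ with $(\xi)=\mathfrak x\mathfrak b$, where $\mathfrak b$ belongs to a fixed finite set of integral ideals. Let $c$ be divisible by $a_0(N\mathfrak b)^k$ for all such $\mathfrak b$. Then $A=c(x-\alpha)/\xi^k$ is integral, and $1\leq|N(A)|\ll N\mathfrak d$. By Dirichlet's unit theorem, we may multiply $\xi$ by a unit so that all conjugates of $A$ have comparable absolute values. We take the $(A_i,\xi_i)$ to be the conjugates of the pairs $(A,\xi)$.
\end{proof}

Each solution thus gives the system of binomial Thue equations
\[ A_i\xi_i^k-A_j\xi_j^k=c(\alpha_j-\alpha_i)\qquad(1\leq i<j\leq n). \]
Let $\mathcal X(B)$ be the set of integers $x$ with $|x|>H^{6.76}$ that satisfy (\ref{twist}) for some $y\geq1$ and $0<|D|\leq B$.

\begin{lemma}\label{clust2}
Let $\eta=1/(1000n)$. There is an injective map from $\mathcal X(B)$ to a union of $O(H^{1-1/n}(\log H)^n)$ clusters, each of which is $(\eta,1)$-admissible and has $G\geq H$.
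\end{lemma}

\begin{proof}
For each $x\in\mathcal X(B)$, fix a factorisation as in Lemma \ref{factor}. After dividing into $O(1)$ classes and renumbering the roots, we may assume that $|A_1|$ and $|A_2|$ are the two smallest of the $|A_i|$. Then all conjugates of $A_1A_2$ are at most $G^2$ in absolute value, where $G=CH$ for a suitable constant $C\geq1$. We send $x$ to the point $(A_1,A_2,\xi_1,\xi_2)$. For this point $\theta=(x-\alpha_2)/(x-\alpha_1)$, which determines $x$.

Next, choose $t=\frac{27}4(1+\eta)^j$ with $j\geq0$ and $G^t<|x|\leq G^{(1+\eta)t}$. By Proposition \ref{baker} there are $O(\log H)$ choices. Put
\[ \lambda=1/n,\qquad\chi=(1+2\eta)t/k,\qquad\tau=(1-\eta)t. \]
For every $\sigma$ we have $|\sigma(\xi_i)|\ll|x|^{1/k}$ and $|\sigma(\theta)-1|\ll1/|x|$. Hence $|\sigma(\xi_i)|\leq G^\chi$ and $|\sigma(\theta)-1|\leq G^{-\tau}$.

Complex conjugation permutes the $A_i$ in the same way as the $\alpha_i$. The ratios $A_j/A_i$ are therefore determined by the signs of the $A_i$ belonging to real roots, together with $n-1$ real parameters of the form $\log|A_i/A_1|$ or $\arg A_i$. Each parameter is $O(\log H)$. Dividing their range into cubes whose side is a small multiple of $G^{-\lambda}$, we obtain $O((G^\lambda\log H)^{n-1})$ classes. Since $\sigma(r)$ is one of the ratios $A_j/A_i$, in each class we have $\sigma(r)=\mu^k(1+w)$ with $\mu$ fixed and $|w|\leq G^{-\lambda}$. As $s^k=\theta/r$, the formula for $\sigma(s)$ in (I) holds up to a $k$th root of unity. We divide into $O(1)$ further classes according to these roots of unity, and absorb them into $\mu$. Then (I) holds.

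Suppose that two points of one class have the same $r$, and mark the second with an asterisk. By (I), $\sigma(s/s^*)=1+O(G^{-\tau})$ for all $\sigma$. All conjugates of the algebraic integer $\xi_2\xi_1^*-\xi_1\xi_2^*$ are then $O(G^{2\chi-\tau})$. Since $\tau-2\chi>5$, this integer is zero. So $s=s^*$ and $\theta=\theta^*$, whence $x=x^*$. This proves (II).

Finally, $k\geq7n$ and $t\geq27/4$ give
\[ \frac92(1+\eta)\left(\chi+\frac\lambda2\right)\leq\lambda t(1+\eta)\left(\frac9{14}(1+2\eta)+\frac13\right)<0.99\lambda t<\lambda\tau, \]
which is (\ref{adm}) with $d=1$.
\end{proof}

\section{The Determinant Method}

Let $\cZ$ be a cluster with parameters $(G,\lambda,\chi,\tau)$, and let $R$ and $N$ be positive integers. Let $V$ be the space of polynomials in $F[r,s]$ of degree at most $R$ in $r$ and at most $N$ in $s$. Its dimension is $M=(R+1)(N+1)$. The derivation
\[ \cD=r\frac\partial{\partial r}-\frac sk\frac\partial{\partial s} \]
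annihilates $\theta=rs^k$, and multiplies $r^is^e$ by $i-e/k$. For $z=(a,b,u,v)\in\cZ$ and $j\geq0$, we define a linear form on $V$ by
\[ \ell_{z,j}(P)=k^{2j}a^Ru^N\left(\binom{\cD}{j}P\right)(b/a,v/u), \]
and we call $j$ its \emph{order}. On monomials,
\[ \ell_{z,j}(r^is^e)=k^{2j}\binom{i-e/k}{j}a^{R-i}b^iu^{N-e}v^e. \]
This is an integer of $F$. Indeed, the binomial coefficient is $p$-integral for $p\nmid k$, and for $p\mid k$ its valuation is at least $-j\ord_pk-\ord_p(j!)\geq-2j\ord_pk$.

Our first lemma limits the orders in any basis of the dual space $V^*$ made up of these forms.

\begin{lemma}\label{det}
Let $0<\gamma<1$ and $\lambda,\tau\geq\gamma$, and let $G$ be large in terms of $k$ and $\gamma$ only. Suppose that $V^*$ has a basis consisting of forms $\ell_{z,j}$, and let $\bar\jmath$ be the mean of their orders. Then
\[ \frac23(1-\gamma)\sqrt{2\lambda\tau M}\leq R+\chi N+\lambda\bar\jmath+\lambda+\tau+\gamma(R+N+\bar\jmath). \]
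\end{lemma}

\begin{proof}
Let $\Delta$ be the determinant whose rows are indexed by the basis and whose columns are indexed by the monomials $r^is^e$. It is a non-zero algebraic integer, so $|\sigma(\Delta)|\geq1$ for some $\sigma$. Write
\[ (1+w)^{i-e/k}(1+w')^{e/k}=\sum_{l,m\geq0}c^{i,e}_{l,m}w^lw'^m. \]
The left-hand side is at most $2^{R+N}$ in absolute value for $|w|,|w'|\leq1/2$, so Cauchy's inequality gives $|c^{i,e}_{l,m}|\leq2^{R+N+l+m}$. Differentiating $j$ times in $w$ and using (I), we find that
\begin{equation}\label{entry}
\sigma\bigl(\ell_{z,j}(r^is^e)\bigr)=k^{2j}\sigma(a^Ru^N)(1+w)^j\cdot\mu^{ki-e}\cdot\sum_{l\geq j,\,m\geq0}\binom ljc^{i,e}_{l,m}w^{l-j}w'^m.
\end{equation}
We take the first factor out of each row and the second out of each column. The columns contribute $\mu^{M(kR-N)/2}$. By (I),
\[ |\sigma(a)||\mu|^{k/2}\leq2G\qquad\text{and}\qquad|\sigma(u)||\mu|^{-1/2}\leq2G^\chi. \]
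Hence, if $\Delta'$ is the determinant of the series in (\ref{entry}), then
\[ 1\leq|\sigma(\Delta)|\leq\bigl((2k^2)^{\bar\jmath}\,2^{R+N}G^{R+\chi N}\bigr)^M|\Delta'|. \]

We expand $\Delta'$ by multilinearity in the rows. A term arises from a choice of one pair $(l_h,m_h)$ for each row $h$, and it vanishes unless these pairs are distinct. Since $\binom lj\leq2^l$, its absolute value is at most
\[ M!\,2^{M(R+N)}G^{\lambda M\bar\jmath}\prod_h(4G^{-\lambda})^{l_h}(2G^{-\tau})^{m_h}. \]
For large $G$ the last product is at most $\prod_h2^{-l_h-m_h}G^{-(1-\gamma)(\lambda l_h+\tau m_h)}$. Summing over all terms, we obtain
\[ |\Delta'|\leq\bigl(4M2^{R+N}G^{\lambda\bar\jmath}\bigr)^MG^{-(1-\gamma)W}, \]
where $W$ is the least value of $\sum_h(\lambda l_h+\tau m_h)$ over $M$ distinct pairs.

By comparison with the area of a triangle, at most $(t+\lambda+\tau)^2/(2\lambda\tau)$ pairs have $\lambda l+\tau m\leq t$. The $h$th smallest value of $\lambda l+\tau m$ is thus at least $\sqrt{2\lambda\tau h}-\lambda-\tau$, and so
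\[ W/M\geq\tfrac23\sqrt{2\lambda\tau M}-\lambda-\tau. \]
The lemma follows, since $4M\leq4^{R+N}$ and $16^{R+N}(2k^2)^{\bar\jmath}\leq G^{\gamma(R+N+\bar\jmath)}$ for large $G$.
\end{proof}

We now construct bases of small mean order in two ways. The first will be used when $\chi$ is large.

\begin{lemma}\label{wronsk}
Let $J>N$ be an integer, and suppose that $(|\cZ|-N)(J-N)>(N+1)R$. Then the forms $\ell_{z,j}$ with $z\in\cZ$ and $j<J$ span $V^*$.
\end{lemma}

\begin{proof}
Suppose that they all vanish at $P=\sum p_{i,e}r^is^e\neq0$. Apply (I) to the inclusion $F\subset\mathbb C$, and for $|w|<1$ put
\[ \phi_e(w)=(1+w)^{-e/k}\sum_ip_{i,e}\mu^{ki-e}(1+w)^i,\qquad g_z(w)=\sum_{e=0}^N(1+w'_z)^{e/k}\phi_e(w). \]
Then $\ell_{z,j}(P)$ is a non-zero multiple of $g_z^{(j)}(w_z)$, so $g_z$ vanishes to order at least $J$ at $w_z$. The $\phi_e$ are not all zero, and the numbers $(1+w'_z)^{1/k}$ are distinct by (II). Since a non-zero polynomial of degree at most $N$ has at most $N$ roots, $g_z$ is identically zero for at most $N$ points $z$.

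Choose from among the $\phi_e$ a basis of their span, and let $\Omega\neq0$ be its Wronskian. Each derivative $\phi_e^{(j)}$ is $(1+w)^{-e/k-j}$ times a polynomial of degree at most $R$. So $\Omega$ is a power of $1+w$ times a polynomial of degree at most $(N+1)R$. If $g_z\neq0$, we may substitute $g_z$ for one member of the basis, which multiplies $\Omega$ by a non-zero constant. This shows that $\Omega$ vanishes to order at least $J-N$ at $w_z$. The $w_z$ are distinct by (II), so $(|\cZ|-N)(J-N)\leq(N+1)R$, a contradiction.
\end{proof}

The second construction will be used when $\chi$ is bounded.

\begin{lemma}\label{curve}
Let $P_0\in V$ be irreducible over $F$, and suppose that it vanishes at more than $2(R+N)^2$ points of $\cZ$. Then its degree $d_0$ in $s$ is positive, and $V^*$ has a basis of forms $\ell_{z,j}$ with mean order at most $(N+1)/(2d_0)$.
\end{lemma}

\begin{proof}
The values of $r$ are distinct, so $d_0\geq1$. If $P_0$ divided $\cD P_0$, then $\cD P_0$ would be a constant multiple of $P_0$. All monomials of $P_0$ would then have the same value of $i-e/k$, making $P_0$ a monomial times a polynomial in $\theta$ of degree at most $N$. This is impossible, because the values of $\theta$ are distinct.

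By B\'ezout's theorem, an element of $V$ that is not divisible by $P_0$ vanishes at no more than $(R+N)^2$ zeros of $P_0$. So there is a subset $\cZ_1\subset\cZ$ of more than $(R+N)^2$ points at which $P_0=0$ and $\cD P_0\neq0$.

Let $V_j$ be the subspace of $V$ consisting of the multiples of $P_0^j$. For $z\in\cZ_1$ and $P_0^jQ\in V_j$, the Leibniz rule gives
\[ \ell_{z,j}(P_0^jQ)=k^{2j}a^Ru^N\bigl((\cD P_0)^jQ\bigr)(b/a,v/u). \]
By B\'ezout's theorem again, this vanishes for all $z\in\cZ_1$ if and only if $P_0\mid Q$. We can therefore choose forms of order $j$ that give a basis of $(V_j/V_{j+1})^*$. Taken together over all $j$, they form a basis of $V^*$. The sum of their orders is
\[ \sum_{j\geq1}\dim V_j\leq(R+1)\sum_{j\geq1}\max(0,N+1-jd_0)\leq\frac{(R+1)(N+1)^2}{2d_0}, \]
and we divide by $M$.
\end{proof}

Combining these lemmas gives a bound that is uniform in the height of the points.

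\begin{proposition}\label{key}
Let $0<\eta<1$ and $d\in\{1,2\}$. There is a constant $L=L(k,\eta)$ such that every $(\eta,d)$-admissible cluster $\cZ$ with $G\geq L$ satisfies one of the following.
\begin{enumerate}
\item[(i)] $|\cZ|\leq L$.
\item[(ii)] $d=2$, $\chi\leq L$, and there are coprime polynomials $p,q\in F[r]$ of degree at most $L$ such that $p(r)s=q(r)$ at $|\cZ|/L$ or more points of $\cZ$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\nu=\chi+\lambda/(2d)$. Decreasing $\tau$ if necessary, we may assume that equality holds in (\ref{adm}). Then
\[ \eta\leq\lambda\leq4\nu\qquad\text{and}\qquad1\leq\tau\leq9\nu/\eta, \]
so $1$, $\lambda$ and $\tau$ are all $O_\eta(\nu)$. Let $\gamma\in(0,\eta)$ be small in terms of $\eta$, and take
\[ N=\lceil1/\gamma\rceil,\qquad R=\lceil\nu N\rceil. \]

We claim that, for large $G$, no basis of $V^*$ consisting of forms $\ell_{z,j}$ has mean order
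\begin{equation}\label{mean} \bar\jmath\leq\frac N{2d}+1+3\gamma\nu N. \end{equation}
Indeed, $M\geq\nu N^2$ and $2\lambda\tau=9(1+\eta)\nu$, so the left-hand side in Lemma \ref{det} is at least $2(1-\gamma)\sqrt{1+\eta}\,\nu N$. If (\ref{mean}) holds, then the right-hand side is at most
\[ \nu N+\left(\chi+\frac\lambda{2d}\right)N+O_\eta(\nu+\gamma\nu N)=2\nu N\bigl(1+O_\eta(\gamma)\bigr). \]
These estimates are incompatible once $\gamma$ is small enough. We fix such a $\gamma$ and split into two cases.

Suppose first that $\nu\geq1/\gamma$, and put $J=N+\lceil\gamma R\rceil$. Every $j<J$ satisfies $j\leq N+\gamma R\leq3\gamma\nu N$. By the claim, the forms of order less than $J$ do not span $V^*$. Lemma \ref{wronsk} now gives $|\cZ|\leq N+(N+1)/\gamma$, so (i) holds.

Suppose instead that $\nu<1/\gamma$. Then $\chi$ and $R$ are bounded in terms of $\eta$, and we may assume that $|\cZ|>2(R+N)^3$. By the claim, the forms of order $0$ do not span $V^*$, so some non-zero $P\in V$ vanishes on $\cZ$. One of its irreducible factors $P_0$ vanishes at $|\cZ|/(R+N)$ or more points, and Lemma \ref{curve} applies to it. If $d_0\geq d$, the resulting basis satisfies (\ref{mean}), contrary to the claim. So $d=2$ and $d_0=1$. Writing $P_0=p(r)s-q(r)$, we obtain (ii).
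\end{proof}

\section{The Divisor Method}

Alternative (ii) of Proposition \ref{key} arises only for equation (\ref{thue}), and only for solutions bounded by a power of $H$. In this range a standard argument with resultants and the divisor bound is enough.

\begin{lemma}\label{graph}
Let $C\geq1$, and let $p,q\in\mathbb Q[r]$ be coprime of degree at most $C$. The number of large solutions of (\ref{thue}) with $xy\leq H^C$ and $y\,p(b/a)=x\,q(b/a)$ is $O_C(H^\varepsilon)$, uniformly in $p$ and $q$.
\end{lemma}

\begin{proof}
For these solutions $p(b/a)\neq0$, so $b/a$ determines the solution. Let $m=\max(\deg p,\deg q)$. If $m=0$, then $(x,y)$ is fixed and $\max(x,y)^k>H^{k\kappa/2}>H$. By Lemma \ref{small1} there are $O(1)$ solutions. So we assume that $m\geq1$ and that there are at least $2m+1$ solutions.

These solutions impose linear conditions on the coefficients of $p$ and $q$. If $p^*$ and $q^*$ have degree at most $m$ and satisfy the same conditions, then $p^*q-q^*p$ has $2m+1$ roots, so $(p^*,q^*)$ is a constant multiple of $(p,q)$. By Cramer's rule, we may therefore scale $p$ and $q$ to have integer coefficients of absolute value at most $H^{O(1)}$.

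Put $P(X,Y)=X^mp(Y/X)$ and $Q(X,Y)=X^mq(Y/X)$. These forms are coprime, and their resultant $E$ satisfies $0<|E|\leq H^{O(1)}$. Since $\gcd(x,y)=1$, each solution has $P(a,b)=gx$ and $Q(a,b)=gy$ for an integer $g$. Since $\gcd(a,b)=1$, we have $g\mid E$. Setting $\Phi=XP^k-YQ^k$, we obtain
\begin{equation}\label{div} \Phi(a,b)=g^k\mid E^k. \end{equation}

We next show that $\Phi$ has at least two zeros in $\mathbb P^1(\mathbb C)$. Let $c\in\{0,1,2\}$ be the number of the relations $X\mid Q$ and $Y\mid P$ that hold. The rational function $YQ^k/(XP^k)$ has degree $km+1-c$, and it has at most $2m+2-c$ distinct zeros and poles. By the Riemann--Hurwitz formula, at least $km+3-c$ points lie above $\{0,1,\infty\}$. So it takes the value $1$ at $(k-2)m+1\geq2$ or more points, and these are zeros of $\Phi$.

Factor $\Phi$ into irreducible forms over $\mathbb Z$. Their coefficients are at most $H^{O(1)}$. If there are two non-proportional linear factors, then their values determine $(a,b)$ and divide $E^k$, by (\ref{div}). The divisor bound leaves $O(H^\varepsilon)$ possibilities.

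Otherwise there is an irreducible factor of degree $e\geq2$, which we write as $c_0\prod_i(X-\beta_iY)$. The number $\xi=c_0(a-\beta_1b)$ is an integer of $\mathbb Q(\beta_1)$. It determines $(a,b)$ and divides $c_0^{e-1}E^k$. Since $e$ is bounded, there are $O(H^\varepsilon)$ possibilities for the ideal $(\xi)$. The conjugates of $\xi$ have absolute value at most $H^{O(1)}$ and their product is a non-zero integer, so the vector of the logarithms of these absolute values lies in a cube of side $O(\log H)$. Divide this cube into cubes of side $\log2$. Two generators of the same ideal that lie in one small cube differ by a unit whose conjugates all have absolute value at most $2$, and there are $O(1)$ such units of degree at most $e$. Each ideal thus gives $O((\log H)^e)$ values of $\xi$.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{T1}]
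Bennett \cite[Theorem~1.1]{Bennett} proved that, for $ab\neq0$ and $k\geq3$, the equation $|ax^k-by^k|=1$ has at most one solution in positive integers. So $N_k(H)$ is the number of solutions $(a,b,x,y)$, and different solutions have different pairs $(a,b)$. The small solutions are counted by Lemma \ref{small1}. There are $O(H^\kappa\log H)$ large solutions with $ab\leq H^\kappa$.

By Lemma \ref{clust1}, the remaining solutions form $O(H^{(1+8\eta)\kappa}(\log H)^3)$ clusters, and Proposition \ref{key} applies to each of them with $d=2$. In case (i) the cluster has $O(1)$ points. In case (ii) its points satisfy $xy\leq G^{2\chi}\leq H^{2L}$, so it has $O(H^\varepsilon)$ points by Lemma \ref{graph}. We conclude by taking $\eta$ small in terms of $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
Suppose that $ax^k+by^k=1$ in integers. If $xy=0$, then $a=\pm1$ or $b=\pm1$. Otherwise $|a||x|^k-|b||y|^k=\pm1$, so $(|a|,|b|)$ or $(|b|,|a|)$ is counted by $N_k(H)$. At most $8N_k(H)+8H$ of the equations are therefore soluble over $\mathbb Z$. On the other hand, it is shown unconditionally in \cite[Lemma~4]{DM} that $\gg(H/\log H)^2$ of them are soluble over $\mathbb R$ and over every $\mathbb Z_p$. The corollary follows from Theorem \ref{T1}.
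\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
By Lemma \ref{clust2} and Proposition \ref{key} with $d=1$, we have
\begin{equation}\label{XB} |\mathcal X(B)|\ll\bigl(B^{1/n}\bigr)^{1-1/n+\varepsilon}. \end{equation}
This holds for all $B\geq1$, since for bounded $B$ it follows from Proposition \ref{baker}.

Consider a solution not counted in Lemma \ref{small2}, so that $y>H^{29/30}$. From $|f(x)|\geq y^k$ and $k\geq7n$ we get $|x|\gg H^{203/30}$, and hence $|x|>H^{6.76}$. Write $D=D_0m^k$ with $m\geq1$ and $D_0$ free of $k$th powers. Then $x$ determines $D_0$, and the pair $(x,m)$ determines the solution. Choose $B'=B/2^i$ with $B'/2<|D_0|\leq B'$, and put $H'=B'^{1/n}$. We have $x\in\mathcal X(B')$ and $m\leq(2B/B')^{1/k}\ll(H/H')^{1/7}$. By (\ref{XB}), each of the $O(\log H)$ values of $B'$ accounts for
\[ \ll H'^{\,1-1/n+\varepsilon}(H/H')^{1/7}\leq H^{1-1/n+\varepsilon} \]
solutions. Together with Lemma \ref{small2}, this shows that the total number of solutions is
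\[ c_fH+O\bigl(H^{29/30+\varepsilon}+H^{1-1/n+\varepsilon}\bigr)=c_fH+O\bigl(H^{1-1/(16n)}\bigr). \]
Since $H=B^{1/n}$, this is the required formula.
\end{proof}

\end{document}
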